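\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}

\newcommand{\A}{\alpha}
\newcommand{\pd}{\partial}
\newcommand{\X}{\times}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\shc}{\operatorname{sc}}
\newcommand{\TT}{\mathcal{T}}

\begin{document}
\title{Pants complexity and the volume of knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zupan used the dual curve complex and the pants complex of a bridge surface to define the bridge complexity $B$ and the pants complexity $B^P$ of a knot, and he asked whether pants distance estimates hyperbolic volume linearly beyond the 2-bridge case. We show that, up to universal constants, the volume of every hyperbolic knot in $S^3$ lies between $B$ and $B^P$, and that $B^P$ is at most the volume plus a logarithmic term for each short geodesic. For Souto's variant of pants distance we obtain a two-sided linear estimate with no extra term. The same construction shows that the shadow complexity of a link exterior in $S^3$ is comparable to its Gromov norm, replacing the quadratic bound of Costantino and Thurston with a linear one.
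\end{abstract}

\maketitle

\section{Introduction}

Hyperbolic volume can often be read from the pants complex. Brock showed that the volume of a pseudo-Anosov mapping torus is comparable to the translation distance of its monodromy in the pants complex of the fiber \cite{brock}, and Brock and Souto found a similar estimate for strongly irreducible Heegaard splittings \cite{souto}. One of the two inequalities is uniform: by an argument of Agol \cite{agol}, each pants move accounts for a bounded amount of volume. The opposite inequality must produce a short path from a bound on volume, and in these theorems its constant depends on the surface. For knots this is a serious restriction, since no single surface serves for all of them. In fact, Purcell and Zupan have constructed, for every $g$, knots of bounded volume whose genus $g$ bridge numbers are arbitrarily large \cite{purzup}.

In \cite{johnson}, Johnson removes the dependence on a surface by stabilizing, and he suggests that the resulting invariants of 3-manifolds may be related to volume. Zupan extends this construction to knots in \cite{zupan}, defining the \emph{bridge complexity} $B(K)$ and the \emph{pants complexity} $B^P(K)$. Using Lackenby's estimate for alternating links \cite{lackenby}, he bounds the volume of a hyperbolic 2-bridge knot above and below by linear functions of the pants distance of its bridge sphere. He then asks whether there are such bounds for other knots, and in particular for non-alternating ones \cite[Question 4]{zupan}.

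In this paper, we give linear bounds for all hyperbolic knots in $S^3$. The constants do not depend on the knot or on any surface.

\begin{theorem}\label{main}
There is a constant $C$ such that every hyperbolic knot $K \subset S^3$ satisfies
\[ \frac{1}{C}\, B(K) \leq \vol(E(K)) \leq C\, B^P(K) \]
and
\[ B^P(K) \leq C \Big( \vol(E(K)) + \sum_{\gamma} \log \frac{1}{\ell(\gamma)} \Big), \]
where the sum is taken over the primitive closed geodesics of length $\ell(\gamma) < 1/10$. If $\epsilon \leq 1/10$ and no closed geodesic is shorter than $\epsilon$, then
\[ \frac{1}{C} \vol(E(K)) \leq B^P(K) \leq C \log(1/\epsilon) \vol(E(K)). \]
\end{theorem}

The bridge complexity vanishes on 2-bridge knots \cite{zupan}, so the first inequality cannot be reversed. The logarithmic terms record the cost of Dehn filling the tubes around short geodesics. Souto's variant $\delta_P$ of pants distance, which we adapt to bridge splittings in Section \ref{dist}, does not charge for such fillings, and it determines the volume up to a bounded factor.

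\begin{theorem}\label{souto}
For a knot $K \subset S^3$, let $\delta(K)$ be the least value of $\delta_P(\Sigma) + |\chi(\Sigma_K)|$ over all bridge surfaces $\Sigma$. There is a constant $C$ such that every hyperbolic knot satisfies
\[ \frac{1}{C}\, \delta(K) \leq \vol(E(K)) \leq C\, \delta(K). \]
\end{theorem}

The closest earlier work that is uniform in the genus concerns Turaev's shadows, which are two-dimensional relatives of paths in the pants complex. Costantino and Thurston proved that the shadow complexity $\shc(M)$ lies between a linear and a quadratic function of the Gromov norm $\|M\|$, leaving open whether it is linear \cite{costhu}. Manin and Weinberger have since shown that 3-manifolds bound 4-manifolds of almost linear size \cite{manwei}, although their fillings do not come with shadows. We settle the problem for link exteriors in $S^3$. Here $v_3$ and $v_8$ are the volumes of the regular ideal tetrahedron and octahedron.

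\begin{theorem}\label{shadow}
There is a constant $C$ such that every link $L \subset S^3$ satisfies
\[ \frac{v_3}{2v_8}\, \|E(L)\| \leq \shc(E(L)) \leq C\, \|E(L)\|. \]
\end{theorem}

In all three theorems, the new content is the upper bound on complexity. The upper bounds on volume follow from Agol's argument, and in Theorem \ref{shadow} this bound is due to Costantino and Thurston.

Our starting point is another observation from \cite{costhu}: a spine of a closed manifold $M$ is a shadow of the connected sum $M \# \overline{M}$ with its mirror image. A linear bound for $M$ would follow if complexity were additive under connected sum, but this is not known for shadows or for pants distance. We show that for knots in $S^3$ additivity is not needed. Let $X$ be the thick part of $E(K)$, which has a triangulation of size proportional to the volume. We build a short path in a pants complex that describes $X \# \overline{X}$, in such a way that the two summands can be Dehn filled independently. We then fill the mirror summand to obtain $S^3$, and it disappears from the connected sum.

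Here is an outline. Section \ref{dist} recalls the definitions, and Section \ref{twist} contains two lemmas about paths in the pants complex. In Section \ref{layer} we describe Dehn surgeries on a class of links by short paths, and in Section \ref{mirror} we apply this to $X \# \overline{X}$. Section \ref{drill} gives the upper bounds on volume. We prove Theorems \ref{main} and \ref{souto} in Section \ref{hyp} and Theorem \ref{shadow} in Section \ref{shad}, and we end with some questions in Section \ref{quest}.

\section{The distance of a bridge splitting}\label{dist}

All 3-manifolds are compact and oriented. The letter $C$ denotes a universal constant, whose value may change from one occurrence to the next.

A pants decomposition of a surface $S$ of genus $g$ with $p$ punctures has $\xi(S) = 3g-3+p$ curves and $|\chi(S)|$ pairs of pants. These decompositions are the vertices of the \emph{dual curve complex} $C^*(S)$, in which two of them are adjacent if they differ in a single curve. The old and new curves lie in a one-holed torus or a four-holed sphere, called the \emph{support} of the move. The \emph{pants complex} $P(S)$ is the subgraph in which the two curves are required to meet once in the first case and twice in the second. We write $D$ and $D^P$ for the two path metrics.

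The essential curves in a one-holed torus correspond to slopes on the torus, and its pants complex is the Farey graph. Let $d(r,s)$ be the distance between two slopes in this graph, and let $\Delta(r,s)$ be their intersection number. If $r \neq s$, then $s$ has a neighbor $s'$ with $\Delta(r,s') \leq \Delta(r,s)/2$. Thus
\begin{equation}\label{farey}
d(r,s) \leq 1 + \log_2 \Delta(r,s) \qquad \text{for } r \neq s.
\end{equation}

Let $K$ be a knot in a closed manifold $M$. A \emph{$(g,b)$-bridge splitting} $(M,K) = (V,\A) \cup_{\Sigma} (W,\beta)$ is a genus $g$ Heegaard splitting such that $K$ meets each handlebody in $b$ trivial arcs. Let $\Sigma_K = \Sigma \setminus K$. A properly embedded disk in $V$ whose boundary is essential in $\Sigma_K$ is a \emph{compressing disk} if it misses $\A$ and a \emph{cut disk} if it meets $\A$ once. A pants decomposition of $\Sigma_K$ \emph{defines} $(V,\A)$ if each of its curves bounds a disk of one of these two kinds. The distances $D(\Sigma)$ and $D^P(\Sigma)$ are the least distances, in $C^*(\Sigma_K)$ and $P(\Sigma_K)$, from a vertex defining $(V,\A)$ to a vertex defining $(W,\beta)$. Set
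\[ B(\Sigma) = D(\Sigma) - g - b + 1 \qquad \text{and} \qquad B^P(\Sigma) = D^P(\Sigma) - g - b + 1. \]
Zupan shows that these numbers do not increase under stabilization or perturbation and that any two bridge splittings have a common stabilization \cite[Sections 2 and 5]{zupan}. Hence, for $K \subset S^3$, his invariants $B(K)$ and $B^P(K)$ are the least values of $B(\Sigma)$ and $B^P(\Sigma)$ over all bridge surfaces. He also shows that $B^P(K) \geq 1$ for every nontrivial knot \cite[Section 6]{zupan}.

Adapting a definition of Souto \cite{souto}, we say that a vertex $v$ \emph{decomposes} $(V,\A)$ if some of its curves bound disjoint compressing or cut disks that divide $V$ into balls, each meeting $\A$ in at most one arc, and solid tori disjoint from $\A$. Let $\delta_P(\Sigma)$ be the least distance in $P(\Sigma_K)$ from a vertex decomposing $(V,\A)$ to a vertex decomposing $(W,\beta)$. If $v$ defines $(V,\A)$, its disks can be made disjoint by an innermost circle argument. They then divide $V$ into balls whose boundaries meet $\A$ in at most three points, and so in zero or two points. Therefore $\delta_P(\Sigma) \leq D^P(\Sigma)$.

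We use the words \emph{defines} and \emph{decomposes} in the same way for Heegaard splittings with no knot.

\section{Twists and cores}\label{twist}

Let $u$ be a pants decomposition of a closed surface $S$ of genus at least two. We call a multicurve $Z$ \emph{sparse} with respect to $u$ if it is transverse to $u$, every component of $Z$ meets $u$, and every curve of $u$ contains at most one point of $Z$. We may twist along all components of a sparse multicurve at linear cost.

\begin{lemma}\label{L1}
If $Z$ is sparse with respect to $u$ and $\tau$ is a product of powers of Dehn twists about the components of $Z$, then $D^P(u,\tau u) \leq 2\xi(S)$.
\end{lemma}

\begin{proof}
A pair of pants has three boundary circles, so $Z$ meets it in at most one arc. Let $z$ be a component of $Z$, and let $y$ be a curve of $u$ that meets $z$.

If $z$ meets $u$ in no other point, then both sides of $y$ belong to the same pair of pants. In this case $y$ and $z$ lie in a one-holed torus and meet once, and we replace $y$ with $z$. Otherwise the two sides of $y$ belong to different pairs of pants, whose union is a four-holed sphere meeting $Z$ in a single arc. This arc joins two boundary circles on opposite sides of $y$. The frontier of a regular neighborhood of the arc and these two circles is a curve that meets $y$ twice and misses $Z$, and we replace $y$ with this curve.

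In each case we have moved along an edge of $P(S)$ and removed one point of intersection. The components of $Z$ that have not yet become curves of the decomposition still form a sparse multicurve. After $|Z \cap u| \leq \xi(S)$ moves, we reach a vertex $v$ containing $Z$. Since $\tau v = v$,
\[ D^P(u,\tau u) \leq D^P(u,v) + D^P(\tau v, \tau u) \leq 2\xi(S). \qedhere \]
\end{proof}

The next lemma passes from a Heegaard splitting to a bridge splitting. The method of carrying a disk along a path is the one Johnson uses for stabilizations in \cite[Section 5]{johnson}.

\begin{lemma}\label{L2}
Let $M = V \cup_{\Sigma} W$ be a Heegaard splitting of genus $g \geq 2$, and let $K$ be the core of a solid torus $N$ that is cut off from $V$ by a disk $E$. Then $K$ has a $(g,1)$-bridge position with respect to $\Sigma$ with the following property. Suppose that $v_0,\dots,v_n$ is a path in $C^*(\Sigma)$ such that $v_0$ contains $\pd E$ and a meridian of $N$, and $v_n$ defines $W$.
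\begin{enumerate}
\item If $v_0$ defines $V$, then $D(\Sigma) \leq 2n + C$.
\item If $v_0$ defines $V$ and the path lies in $P(\Sigma)$, then $D^P(\Sigma) \leq 2n + C$.
\item If $v_0$ decomposes $V$ and the path lies in $P(\Sigma)$, then $\delta_P(\Sigma) \leq 2n + C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Isotope $K$ to a longitude in the one-holed torus $T = N \cap \Sigma$. Push a short subarc into $W$ to form $\beta$, and push the rest into $N$ to form $\A$. Let $G \subset T$ be a small disk containing the short subarc.

Say that a pants decomposition of $\Sigma_K$ \emph{lies over} a decomposition $v$ of $\Sigma$ if it consists of $\pd G$ and curves that represent those of $v$, where one curve $y \in v$ is represented twice and $G$ lies in the annulus between the two copies.

There is a pants decomposition of $T \setminus K$ whose curves bound compressing disks in $(N,\A)$: take the boundary of a neighborhood of a bridge disk for $\A$, together with a meridian on either side of it. With the curves of $v_0$ outside the interior of $T$, this gives a vertex that defines or decomposes $(V,\A)$ whenever $v_0$ defines or decomposes $V$. The configuration in $N$ is unique up to homeomorphism. Hence a universally bounded number of pants moves in $T \setminus K$ leads from this vertex to one lying over $v_0$.

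Suppose now that we have reached a vertex lying over $v_i$, with doubled curve $y$. If the move from $v_i$ to $v_{i+1}$ does not remove $y$, we perform the same move in $\Sigma_K$. If it does, choose a pair of pants of $v_i$ adjacent to $y$ and a boundary curve $x \neq y$ of it. One copy of $y$ separates this pair of pants from the one containing $\pd G$. A single pants move replaces that copy with a curve enclosing $x$ and $\pd G$. The result again lies over $v_i$, now with doubled curve $x$, and we proceed as before.

After at most $2n$ moves we reach a vertex lying over $v_n$. The arc $\beta$ lies in a small collar of $G$, so every curve of this vertex bounds a disk in $W$ missing $\beta$. Thus the vertex defines $(W,\beta)$.
\end{proof}

\section{Surgery on layered links}\label{layer}

Let $H$ be a handlebody of genus $h \geq 2$, and let $u$ be a pants decomposition of $\pd H$ that defines $H$. The double $DH = H \cup \overline{H}$ is a connected sum of copies of $S^2 \X S^1$. We say that a link $L \subset DH$ has $k$ \emph{layers} if it is isotopic to
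\[ (Z_1 \X \{1\}) \cup \dots \cup (Z_k \X \{k\}) \]
in a collar $\pd H \X [0,k+1] \subset H$, where $\pd H \X \{0\} = \pd H$ and each $Z_i$ is a multicurve that is sparse with respect to $u$. Different layers may cross one another on $\pd H$ any number of times. We refer to the second coordinate of the collar as \emph{depth}.

\begin{lemma}\label{L3}
Suppose that $L \subset DH$ has $k$ layers and $m$ components, and that $M$ is obtained by Dehn surgery on $L$ with arbitrary slopes. Then there is a Heegaard splitting $M = V \cup_{\Sigma} W$ of genus $g = h+m$, and there are vertices $v,w \in P(\Sigma)$, with the following properties.
\begin{enumerate}
\item The vertex $w$ defines $W$, and $D^P(v,w) \leq 15kg$.
\item For each component $z$ of $L$, a curve of $v$ bounds a disk that cuts off from $V$ the solid torus glued in along $z$. The one-holed torus in which this solid torus meets $\Sigma$ contains one further curve of $v$, whose slope is that of the meridian of $z$ in $DH$.
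\item All other curves of $v$ bound disks in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first stabilize the splitting $H \cup \overline{H}$ once for each component of $L$. Put the multicurves $Z_i$ in general position. For each component $z$, choose a point where it crosses a curve $y$ of $u$, and assign $z$ to $y$. If $j$ components are assigned to $y$, replace $y$ with $2j+1$ nearby parallel copies, and allot to each of these components its own pair of consecutive annuli between the copies.

Near the chosen point of $z$, attach a small unknotted 1-handle to $H$ with one foot in each of the two annuli allotted to $z$. The first foot is centered on $z$, and the second lies just beside $z$. Let $\rho_z \subset \pd H$ be a short arc joining the centers of the feet and crossing the copy of $y$ between them once. We make these choices so that the feet and $\rho_z$ miss all the other components of all the $Z_i$. Let $V_0$ be the union of $H$ and the new handles, let $W$ be the closure of its complement in $DH$, and let $\Sigma = \pd V_0$.

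Let $a_z$ be the meridian of the new handle. Let $b_z$ be the boundary of its canceling disk in $W$, which runs over the handle and along $\rho_z$, and let $T_z$ be the one-holed torus filled by $a_z$ and $b_z$. We use three pants decompositions of $\Sigma$.
\begin{itemize}
\item The vertex $u'$ consists of the curves of $u$, with their parallel copies, and the curves $a_z$.
\item The vertex $u''$ is obtained from $u'$ by replacing, for each $z$, the copy of $y$ between the two feet with $\pd T_z$.
\item The vertex $w$ is obtained from $u''$ by replacing each $a_z$ with $b_z$.
\end{itemize}
Each replacement is a pants move, so $D^P(u',u'') \leq m$ and $D^P(u'',w) \leq m$. Since $u$ defines both $H$ and $\overline{H}$, the vertex $u''$ defines $V_0$ and $w$ defines $W$.

The curve $\pd T_z$ bounds a disk that cuts off a solid torus $N_z$ from $V_0$, and these solid tori are disjoint. If $z \subset Z_i$, we may take the core $c_z$ of $N_z$ to run through the handle, descend vertically from both feet to depth $i$, and close up along $\rho_z \X \{i\}$.

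Next we slide the handles so that these cores become the link $L$. Let $z^+$ and $z^-$ bound a thin annular neighborhood of $z$ in $\pd H$ that contains the first foot and misses the second, with $\rho_z$ crossing $z^+$ once. For $z \subset Z_i$, push this annulus into $H$ to obtain a properly embedded annulus $A_z \subset V_0$, made of two vertical walls and a floor at depth $i + \frac{1}{2}$. Let $\sigma_i \colon V_0 \to V_0$ be the product of the twists along the disjoint annuli $A_z$ with $z \subset Z_i$, and let
\[ \sigma = \sigma_1 \circ \sigma_2 \circ \dots \circ \sigma_k. \]

We claim that the link $\bigcup_z \sigma(c_z)$ is isotopic to $L$ in $DH$. Fix $z \subset Z_i$. The curve $c_z$ crosses $A_z$ exactly once, at depth $i$, and it misses all the other annuli. Thus the maps $\sigma_j$ with $j > i$ fix it, and $\sigma_i$ adds to it a detour running once around $z^+$ at depth $i$. The maps $\sigma_j$ with $j < i$ are supported at depth less than $i$ and away from $\rho_z$, so they fix the result. Hence $\sigma(c_z) = \sigma_i(c_z)$. Now $c_z$ bounds a disk in $DH$, formed by $\rho_z \X [0,i]$ and the canceling disk, and this disk misses the other curves $\sigma(c_{z'})$. Sliding across it moves $\sigma(c_z)$ to a simple closed curve at depth $i$ parallel to $z$. These slides can be done simultaneously, which proves the claim.

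We may therefore perform the surgery on the cores of the solid tori $\sigma(N_z)$. It changes $V_0$ into another handlebody $V$ with the same boundary, and $M = V \cup_{\Sigma} W$. The vertex $v = \sigma(u'')$ has properties (2) and (3).

It remains to bound $D^P(v,w)$. Let $Z_i^{\pm}$ be the union of the curves $z^{\pm}$ with $z \subset Z_i$. Both multicurves are sparse with respect to $u'$, and $\sigma_i$ restricts on $\Sigma$ to a product of twists about $Z_i^+$ followed by a product of twists about $Z_i^-$. By Lemma \ref{L1}, $D^P(u',\sigma_i u') \leq 4\xi(\Sigma)$. Since the maps $\sigma_i$ act on $P(\Sigma)$ by isometries, $D^P(u',\sigma u') \leq 4k\xi(\Sigma)$. It follows that
\[ D^P(v,w) \leq D^P(\sigma u'',\sigma u') + D^P(\sigma u',u') + D^P(u',w) \leq 3m + 4k(3g-3) \leq 15kg. \qedhere \]
\end{proof}

\section{A manifold and its mirror image}\label{mirror}

Throughout this section, $X$ is a connected 3-manifold whose boundary consists of tori $T_0,\dots,T_p$, and $X$ has a simplicial triangulation with $t$ tetrahedra. For each $i$, fix an essential simple closed curve $s_i$ in the 1-skeleton of $T_i$. For a choice of slopes $r = (r_0,\dots,r_p)$, let $X(r)$ denote the Dehn filling. Let $M = X(s)$, and let $U = U_0 \cup \dots \cup U_p$ be the link formed by the cores of the filling solid tori in $M$.

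\begin{lemma}\label{L4}
The manifold $M$ has a simplicial triangulation $\TT$ with at most $Ct$ tetrahedra such that $U$ is isotopic to a union of disjoint cycles in the dual 1-skeleton, and such that the vertices can be colored with four colors, with all four appearing in every tetrahedron.
\end{lemma}

\begin{proof}
To fill $T_i$, attach the cone on $s_i$ as a meridian disk. Then fill the remaining sphere, which consists of $T_i$ cut along $s_i$ and two copies of the disk, with the cone on that sphere. This divides $M$ into at most $Ct$ embedded tetrahedra.

In the dual graph of the sphere, choose a simple path that joins the two copies of some triangle of the disk and otherwise stays in the annulus obtained from $T_i$. The cones on its triangles form a cycle in the dual 1-skeleton of $M$. This cycle crosses the meridian disk once, and in the complementary ball it follows a concentric sphere, so it is unknotted there. Hence it is a core of the solid torus.

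Let $\TT$ be the barycentric subdivision, with each vertex colored by the dimension of the simplex it comes from. Each old tetrahedron is the cone on its subdivided boundary. We may therefore replace each passage of $U$ through an old tetrahedron with a simple path in the new dual 1-skeleton that follows a concentric sphere. These paths are unknotted, so the isotopy class of $U$ does not change.
\end{proof}

The key point is that, after taking the connected sum with the mirror image, a bounded number of layers suffices.

\begin{lemma}\label{L5}
There is a handlebody $H$ of genus at most $Ct$ and a link $L = U \cup Z \cup \overline{U}$ in $DH$, with at most eight layers and at most $Ct$ components, such that an integral surgery on $Z$ turns $(DH, U \cup \overline{U})$ into $(M,U) \# (\overline{M},\overline{U})$. Here the connected sum is taken away from the links.
\end{lemma}

\begin{proof}
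Let $H$ be a regular neighborhood of the dual 1-skeleton of $\TT$. Each edge $e$ of $\TT$ determines a curve $z_e \subset \pd H$, where the 2-cell dual to $e$ meets $\pd H$, and these curves are disjoint. Choose a maximal tree in the 1-skeleton of $\TT$, and let $Z$ be the union of the curves $z_e$ with $e$ not in the tree. Attaching 2-handles to $H$ along $Z$ yields the complement $M^{\circ}$ of a neighborhood of the tree, which is $M$ with an open ball removed.

The double of $M^{\circ}$ is $M \# \overline{M}$. In this double, each 2-handle and its mirror image form a solid torus whose meridian is parallel to the attaching curve. Thus $M \# \overline{M}$ is obtained from $DH$ by surgery on $Z \subset \pd H$ with the framing given by $\pd H$. The link $U$ lies in the interior of $H$, and its mirror image $\overline{U}$ lies in the interior of $\overline{H}$.

It remains to find the layers. The surface $\pd H$ meets each tetrahedron in a sphere with four holes, one in each face. The six edges of the tetrahedron contribute six disjoint arcs of the curves $z_e$, one joining each pair of holes. In this four-holed sphere, choose a curve that encloses two holes and the arc between them, so that it meets each of the six arcs at most once. These curves, together with the curves in which $\pd H$ meets the triangles of $\TT$, form a pants decomposition $u$ that defines $H$.

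Sort the edges of $\TT$ into six classes according to the colors of their endpoints. A tetrahedron contains only one edge of each class, so the curves of $Z$ in any one class form a sparse multicurve. Since all the curves of $Z$ are disjoint, we can move the six classes to six different levels near $\pd H$.

Finally, $U$ passes through each tetrahedron at most once. Draw it on $\pd H$ by following, in each tetrahedron it visits, the arc between the appropriate two holes, and joining consecutive arcs across the curve of $u$ that separates them. This gives a sparse multicurve. Each of its components is a longitude of the solid torus formed by the part of $H$ in the tetrahedra it visits, so pushing the multicurve into $H$ gives $U$. Pushing it into $\overline{H}$ gives $\overline{U}$. These are the remaining two layers, one on each side of $Z$.
\end{proof}

We can now prove the estimate on which Theorems \ref{main} and \ref{souto} rest.

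\begin{theorem}\label{tech}
Let $r$ and $r'$ be any two choices of slopes on $\pd X$, and let $K \subset X(r)$ be the core of the solid torus attached to $T_0$. Then the knot $K$ in $X(r) \# \overline{X(r')}$ has a $(g,1)$-bridge surface $\Sigma$ with $g \leq Ct$ and
\begin{align*}
D(\Sigma) &\leq Ct, \\
\delta_P(\Sigma) &\leq C \big( t + d(s_0,r_0) \big), \\
D^P(\Sigma) &\leq C \Big( t + \sum_{i} d(s_i,r_i) + \sum_i d(s_i,r'_i) \Big).
\end{align*}
\end{theorem}

\begin{proof}
By Lemma \ref{L5}, the manifold $X(r) \# \overline{X(r')}$ is obtained by surgery on $L \subset DH$, with integral slopes on $Z$, the slopes $r$ on $U$, and the mirror images of the slopes $r'$ on $\overline{U}$. Lemma \ref{L3} provides a Heegaard splitting of genus $g \leq Ct$ and vertices $v$ and $w$ with $D^P(v,w) \leq Ct$. The knot $K$ is the core of the solid torus glued in along $U_0$.

For each component of $L$, replace the curve of $v$ representing the old meridian with the curve representing the surgery slope. The resulting vertex $v'$ defines $V$. Each replacement takes at most one move in $C^*(\Sigma)$. In $P(\Sigma)$ it takes one move for a component of $Z$, $d(s_i,r_i)$ moves for $U_i$, and $d(s_i,r_i')$ moves for $\overline{U}_i$. Applying Lemma \ref{L2} to paths from $v'$ to $w$ gives the bounds on $D(\Sigma)$ and $D^P(\Sigma)$.

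If we make the replacement only for $U_0$, we obtain a vertex that decomposes $V$ and lies within $d(s_0,r_0)$ pants moves of $v$. Lemma \ref{L2} then gives the bound on $\delta_P(\Sigma)$.
\end{proof}

We record a first consequence, which holds for all knots. Suppose that $K$ lies in the 1-skeleton of a simplicial triangulation of $S^3$ with $n$ tetrahedra. After two barycentric subdivisions, $X = E(K)$ is a subcomplex whose boundary contains a meridian $s_0$ in its 1-skeleton. Taking $r = r' = s$ in Theorem \ref{tech} shows that $B^P(K) \leq Cn$.

\section{Upper bounds for volume}\label{drill}

The next lemma is the drilling argument of Agol \cite{agol}, adapted to bridge splittings. We make no attempt to find the best constant. We use three facts about the Gromov norm of a manifold with torus boundary \cite[Chapter 6]{thurston}: it is at most the number of tetrahedra in a triangulation, it does not increase under Dehn filling, and it equals $\vol/v_3$ in the hyperbolic case.

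\begin{lemma}\label{L6}
If $\Sigma$ is a bridge surface for a hyperbolic knot $K \subset S^3$, then
\[ \vol(E(K)) \leq C \big( \delta_P(\Sigma) + |\chi(\Sigma_K)| \big). \]
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_n$ be a path realizing $\delta_P(\Sigma)$. Insert a product $\Sigma \X [0,n]$ between $V$ and $W$ in which $K$ is vertical. For each curve $x$ and each maximal interval $[i,j]$ of indices for which $x$ belongs to the path, remove a thin regular neighborhood of $x \X [i,j]$. These neighborhoods are disjoint solid tori. Horizontal pairs of pants divide what remains of $\Sigma_K \X [0,n]$ into one block for each move and products of pairs of pants with intervals. We absorb the products into the adjacent pieces. There are only two kinds of blocks, one for each kind of pants move.

Next consider $V$, and the disks that divide it into balls and solid tori. Any arc of $\A$ in one of the balls is unknotted, since trivial arcs contain no local knots. We may therefore cut along further disks until each ball meets $\Sigma_K$ in a single pair of pants, and the curves of $v_0$ remaining on each solid torus are essential in its boundary and are not meridians. These remaining curves are parallel. Remove a neighborhood of the core of each solid torus, and cut along annuli running from the remaining curves to this neighborhood. Now $V$ is divided into one piece for each pair of pants of $v_0$. Each piece is a ball, a ball with an unknotted arc removed, or the product of an annulus and an interval. We treat $W$ in the same way.

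We have drilled a link out of $E(K)$ and divided the resulting manifold $Y$ into $n + 2|\chi(\Sigma_K)|$ pieces along disjoint disks, annuli and pairs of pants. The pieces, with these surfaces marked in their boundaries, come in finitely many homeomorphism types. A disk, an annulus and a pair of pants each have a finite mapping class group when the boundary is not fixed, so each has a triangulation in which every mapping class is simplicial. Extend these triangulations over the finitely many types of pieces. This gives a triangulation of $Y$ with at most $C(n + |\chi(\Sigma_K)|)$ tetrahedra. Since $E(K)$ is a Dehn filling of $Y$, the lemma follows.
\end{proof}

The invariant $B^P(K)$ may be realized by a surface of very large genus, so we need to discard its trivial part. This is the purpose of Zupan's critical components \cite[Section 7]{zupan}. We include a direct proof of the statement we need.

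\begin{lemma}\label{L7}
A prime knot $K \subset S^3$ has a bridge surface $\Sigma'$ with
\[ D^P(\Sigma') + |\chi(\Sigma'_K)| \leq 4B^P(K) + 3. \]
\end{lemma}

\begin{proof}
Choose a $(g,b)$-bridge surface $\Sigma$ with $B^P(\Sigma) = B^P(K)$, and choose a path realizing $D^P(\Sigma)$. Call a curve \emph{fixed} if it belongs to every vertex of the path. A fixed curve bounds disks on both sides, and their union is a sphere meeting $K$ in zero or two points. In particular, the curve separates $\Sigma$. We may take these spheres to be disjoint.

Cut $\Sigma_K$ along the fixed curves into subsurfaces $\Sigma_j$. Suppose that $\Sigma_j$ has genus $g_j$, that $q_j$ of its boundary curves bound compressing disks, and that its remaining boundary curves and punctures number $2b_j$. Let $n_j$ be the number of moves that take place in $\Sigma_j$, and set $e_j = g_j + \max\{b_j - 1,0\}$. The subsurfaces with $b_j > 0$ are joined in a tree by the fixed curves that bound cut disks. It follows that $\sum e_j = g + b - 1$, and so
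\[ B^P(K) = \sum_j (n_j - e_j). \]

Every curve of the initial vertex in the interior of $\Sigma_j$ is eventually moved. Therefore
\[ n_j \geq \xi(\Sigma_j) = 3g_j - 3 + 2b_j + q_j \geq 2e_j - 1. \]
The last inequality is immediate if $b_j \geq 1$ or $e_j = 0$, and in the remaining case it holds because $g_j \geq 1$ and $q_j \geq 1$. Thus $n_j - e_j \geq (n_j - 1)/2$. In particular, each integer $n_j - e_j$ is nonnegative, and we conclude that $n_j \leq 2B^P(K) + 1$ for every $j$.

Cutting along the spheres expresses $K$ as a connected sum. Since $K$ is prime, one of the subsurfaces $\Sigma_j$ becomes a bridge surface $\Sigma'$ for $K$ when its boundary is capped with disks and once-punctured disks. Capping sends each pants move in $\Sigma_j$ to a pants move or to a trivial move, and it sends the endpoints of the path to vertices defining the two sides of $\Sigma'$. Hence $D^P(\Sigma') \leq n_j$. Finally, $|\chi(\Sigma'_K)| \leq |\chi(\Sigma_j)| \leq \xi(\Sigma_j) + 1 \leq n_j + 1$.
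\end{proof}

\section{Complexity and hyperbolic volume}\label{hyp}

To bring in the geometry, we use a theorem of J\o rgensen and Thurston, for which Kobayashi and Rieck give a detailed proof.

\begin{theorem}[\cite{thurston,kobrie}]\label{JT}
Let $Y$ be a complete hyperbolic 3-manifold of finite volume, and let $X \subset Y$ be the neighborhood of a fixed positive radius of its thick part, taken with respect to a fixed Margulis constant. Then $X$ has a triangulation with at most $C \vol(Y)$ tetrahedra.
\end{theorem}

We choose the Margulis constant small enough that $Y \setminus X$ consists of cusps and of tubes around geodesics shorter than $1/10$. We also use one feature of the construction in \cite{kobrie}. The tetrahedra are obtained by subdividing the intersections of $X$ with the Voronoi cells of a net, so each of them lifts to a subset of $\mathbb{H}^3$ of diameter at most $C$. After two barycentric subdivisions, we may assume that the triangulation is simplicial.

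Now let $Y$ be the complement of a hyperbolic knot $K \subset S^3$, and let $t \leq C \vol(Y)$ be the number of tetrahedra in $X$. Let $T_0$ be the boundary of the cusp, and let $T_1,\dots,T_p$ be the boundaries of the tubes, whose cores have lengths $\ell_1,\dots,\ell_p$. Let $r_0$ be the meridian of $K$, and for $i \geq 1$ let $r_i$ be the meridian of the $i$th tube. Thus $X(r) = S^3$, and $K$ is the core of the solid torus attached to $T_0$. Choose the curves $s_i$ as in Section \ref{mirror}.

\begin{lemma}\label{L8}
We have
\[ d(s_0,r_0) \leq Ct \qquad \text{and} \qquad \sum_{i=1}^p d(s_i,r_i) \leq C \Big( t + \sum_{i=1}^p \log \frac{1}{\ell_i} \Big). \]
\end{lemma}

\begin{proof}
Let $m_i$ be the number of edges in $s_i$, so that $\sum m_i \leq 6t$. The curve $s_i$ is homotopic in $Y$, fixing a point of $T_i$, to a loop of length at most $Cm_i$.

If $i \geq 1$, then $s_i$ winds $\Delta(s_i,r_i)$ times around the core of the tube. Hence $\Delta(s_i,r_i)\, \ell_i \leq Cm_i$, and (\ref{farey}) gives $d(s_i,r_i) \leq C(m_i + \log(1/\ell_i))$. Summing proves the second inequality.

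The torus $T_0$ is an embedded horotorus at bounded distance from the thick part. Its shortest essential curve therefore has length at least $1/C$, and so its area is at least $1/C$. The parabolic element represented by $s_0$ moves a point of the corresponding horosphere a hyperbolic distance of at most $Cm_0$, so the Euclidean length of the slope $s_0$ is at most $e^{Cm_0}$. Since $S^3$ has no metric of negative curvature, the $2\pi$ theorem of Gromov and Thurston \cite{blehod} shows that the Euclidean length of $r_0$ is at most $2\pi$. The intersection number of two slopes is at most the product of their lengths divided by the area. Thus $\Delta(s_0,r_0) \leq e^{Cm_0}$, and the first inequality follows from (\ref{farey}).
\end{proof}

We are ready to prove the first two theorems.

\begin{proof}[Proof of Theorems \ref{main} and \ref{souto}]
Apply Theorem \ref{tech} with $r' = r$. The ambient manifold is $S^3 \# \overline{S^3} = S^3$, and the knot is $K$. We obtain a $(g,1)$-bridge surface $\Sigma$ for $K$ with $|\chi(\Sigma_K)| = 2g \leq Ct$. By Lemma \ref{L8},
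\[ D(\Sigma) \leq Ct, \qquad \delta_P(\Sigma) \leq Ct, \qquad D^P(\Sigma) \leq C \Big( t + \sum_{i=1}^p \log \frac{1}{\ell_i} \Big). \]
We have $t \leq C \vol(E(K))$, $B(K) \leq D(\Sigma)$ and $B^P(K) \leq D^P(\Sigma)$, so this proves the upper bounds for $B(K)$, $\delta(K)$ and $B^P(K)$. If every $\ell_i$ is at least $\epsilon$, then the last sum is at most $p \log(1/\epsilon)$, and $p \leq Ct$.

In the other direction, Lemma \ref{L6} states that $\vol(E(K)) \leq C\delta(K)$. A hyperbolic knot is prime, so Lemma \ref{L7} gives $\delta(K) \leq 4B^P(K) + 3 \leq 7B^P(K)$. Hence $\vol(E(K)) \leq CB^P(K)$.
\end{proof}

\section{Shadow complexity of links}\label{shad}

Suppose that a 4-manifold collapses onto a properly embedded, locally flat simple polyhedron $P$, and that $\pd P$ is a link in its boundary. Then $P$ is a \emph{shadow} of the exterior of this link. The \emph{shadow complexity} $\shc$ of a 3-manifold with empty or toral boundary is the least number of vertices in a shadow. We use the following facts from \cite[Chapter IX]{turaev} and \cite[Section 3]{costhu}.
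\begin{enumerate}
\item[(a)] Shadow complexity vanishes on Seifert fibered manifolds, and it is subadditive under connected sum and under gluing two manifolds along a boundary torus. In particular, it does not increase under Dehn filling.
\item[(b)] Suppose that a further link in the boundary of the 4-manifold projects to a generic collection of curves in $P$. Attaching the mapping cylinder of the projection to $P$ gives a shadow of the exterior of the enlarged link. Its new vertices are the double points of the projection and the points where it crosses the singular set of $P$.
\end{enumerate}

\begin{lemma}\label{L9}
If $X$ is as in Section \ref{mirror}, then $\shc(X \# \overline{X}) \leq Ct$.
\end{lemma}

\begin{proof}
Let $M$, $U$, $\TT$ and $M^{\circ}$ be as in Lemmas \ref{L4} and \ref{L5}, taking $M^{\circ}$ to be the complement of a thin neighborhood of the maximal tree. Let $P$ be the intersection of $M^{\circ}$ with the dual 2-skeleton of $\TT$. This is a properly embedded simple polyhedron with one vertex in each tetrahedron and one boundary circle for each edge of the tree, and $M^{\circ}$ collapses onto it. Thus $M^{\circ} \X [0,1]$ collapses onto the locally flat polyhedron $P \X \{\frac{1}{2}\}$, and its boundary is $M \# \overline{M}$.

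The links $U \X \{0\}$ and $U \X \{1\}$ are $U$ and $\overline{U}$. Both project to the singular set of $P$ and pass through each tetrahedron at most once. After a small isotopy, their projections are generic and have a bounded number of double points and crossings with the singular set in each tetrahedron. By (b), the exterior of $U \cup \overline{U} \cup \pd P$ in $M \# \overline{M}$ has a shadow with at most $Ct$ vertices. Filling the components of $\pd P$ back in gives $X \# \overline{X}$, and (a) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shadow}]
The lower bound is proved in \cite{costhu}. For the upper bound, suppose first that $L$ is hyperbolic, and let $X \subset E(L)$ be given by Theorem \ref{JT}. Both $E(L)$ and $S^3$ are Dehn fillings of $X$. Hence $E(L) = E(L) \# \overline{S^3}$ is a Dehn filling of $X \# \overline{X}$, and Lemma \ref{L9} gives $\shc(E(L)) \leq C \vol(E(L))$.

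In general, spheres and tori divide $E(L)$ into Seifert fibered pieces and hyperbolic pieces $Y_j$. All of these spheres and tori separate, and each $Y_j$ is itself homeomorphic to the exterior of a link in $S^3$ \cite{budney}. By (a) and the hyperbolic case,
\[ \shc(E(L)) \leq \sum_j \shc(Y_j) \leq C \sum_j \vol(Y_j) = Cv_3 \|E(L)\|, \]
where the last equality is the additivity of the Gromov norm \cite{soma}.
\end{proof}

By (a), the same upper bound holds for every closed manifold obtained by Dehn surgery on $L$. It also follows that shadow complexity is additive, up to a universal factor, under connected sums of knots in $S^3$, since the Gromov norm is additive.

\section{Questions}\label{quest}

We have not shown that the sum over short geodesics in Theorem \ref{main} is necessary. Our proof charges each tube only for the Farey distance between its meridian and a short curve on its boundary, and we expect that this cost cannot be avoided.

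\begin{question}
Is $B^P(K)$ comparable to $\vol(E(K)) + \sum_i d(s_i,r_i)$, where $r_i$ is the meridian of the $i$th Margulis tube and $s_i$ is a shortest slope on its boundary?
\end{question}

The assumption that the ambient manifold is $S^3$ enters the upper bounds on complexity when we remove the mirror summand. For a hyperbolic knot $K$ in any closed manifold $M$, Theorem \ref{tech} still bounds the bridge complexity of $K$ in $M \# \overline{M}$ linearly in the volume. Our method does not remove this summand in general, and so the problem of Costantino and Thurston remains open for arbitrary closed manifolds.

\begin{question}
Is there a constant $C$ such that $B(M,K) \leq C\, B(M \# M',K)$ whenever both sides are defined? For a fixed manifold $M$, is $B(M,K)$ at most a constant multiple of the volume of $M \setminus K$ for all hyperbolic knots $K$?
\end{question}

Finally, the constants in our proofs come from triangulating the thick part and are very large.

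\begin{question}
What is the supremum of $\shc(E(K))/\vol(E(K))$ over all hyperbolic knots in $S^3$?
\end{question}

\end{document}
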